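\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\providecommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\def\p{\partial}
\def\ls{\lesssim}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\PP{\mathbb P}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cN{\mathcal N}
\def\cR{\mathcal R}

\title[Reynolds-Independent Stability of the Inflow Problem]{Reynolds-Independent Stability of the Inflow Problem for the 3D Navier--Stokes System}
\author{Claude}
\date{Autonomous unpublished manuscript}

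\begin{document}

\begin{abstract}
We prove that inflow stabilizes the 3D incompressible Navier--Stokes system with Dirichlet boundary data, uniformly in the viscosity $\nu$. The reference state is any steady Euler flow that carries all particles from inlet to outlet and has no growing or neutral mode. Compatible disturbances below a size independent of $\nu$ produce global smooth solutions, which forget their initial state at an exponential rate independent of $\nu$. The inviscid limit holds uniformly for all time. The spectral hypothesis is necessary for uniform linear stability. We verify it for shear flows under an explicit Lipschitz bound, and for source and sink flows in every spherical shell.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ solve $\p_tf+\lambda\p_xf-\nu\p_x^2f=0$ on $(0,L)$, with $\lambda>0$ and $f=0$ at both ends. For the weight $w=e^{-Ax}$,
\[
\frac{d}{dt}\int wf^2+(\lambda A-\nu A^2)\int wf^2+2\nu\int w|\p_xf|^2=0 .
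\]
So $f$ decays at a rate independent of $\nu$, although it forms a layer of width $\nu$ at $x=L$. Guo and Wang \cite{GW} used this weight, with $\nu=0$, to prove global stability of nearly uniform shear flows for the 3D Euler system in a finite pipe. They suggested that such flows may act as local attractors for Navier--Stokes flows in the inviscid limit.

Three things stand between the identity above and the Navier--Stokes system with prescribed boundary velocity. The vorticity has no local boundary condition. The velocity gradient has size $1/\nu$ at the outlet. Finally, the weight does not annihilate the pressure, through which the outlet layer acts back on the inlet with a strength that does not vanish with $\nu$. We show that the energy dissipation controls the pressure uniformly in $\nu$, with one third of a derivative to spare. The feedback is therefore compact, and stability at all large Reynolds numbers is decided by an inviscid eigenvalue problem.

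\subsection{3D Incompressible Navier--Stokes System}

Let $\Omega$ be a smooth bounded connected domain in $\R^3$, or a channel $(0,L)\times\mathbb T^2$ with arbitrary periods. Let $n$ be its outward normal. We fix a smooth steady Euler flow,
\[
u_s\cdot\nabla u_s+\nabla p_s=0,\qquad\dive u_s=0\quad\text{in }\bar\Omega,
\]
with $u_s\cdot n\ne0$ on $\p\Omega$. The boundary is then the disjoint union of the inlet $\gamma_-=\{u_s\cdot n<0\}$ and the outlet $\gamma_+=\{u_s\cdot n>0\}$. We study
\begin{equation}\label{NS}
\begin{cases}
\p_tu+u\cdot\nabla u-\nu\Delta u+\nabla P=f,\quad\dive u=0&\text{in }\Omega,\\
u=u_s+g&\text{on }\p\Omega .
\end{cases}
\end{equation}
Here $f$ and $g$ are smooth on $\R\times\bar\Omega$ and $\dive g=0$. Every smooth boundary disturbance with zero total flux is the trace of such a $g$. We put
\[
\eps=\norm{f}_{W^{28,\infty}(\R\times\Omega)}+\norm{g}_{W^{28,\infty}(\R\times\Omega)},
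\]
and we do not try to minimize the number of derivatives.

$\bullet$ \textit{Flushing Condition.} We assume
\begin{equation}\label{F}\tag{F}
u_s\cdot\nabla\theta\ge1\text{ in }\bar\Omega\ \text{ for some }0\le\theta\in C^\infty(\bar\Omega).
\end{equation}
If every backward trajectory of $u_s$ reaches $\gamma_-$, the travel time from $\gamma_-$ is such a function.

$\bullet$ \textit{Spectral Condition.} The inviscid eigenvalue problem is
\begin{equation}\label{EV}
\begin{cases}
\lambda z+u_s\cdot\nabla z+z\cdot\nabla u_s+\nabla q=0,\quad\dive z=0\quad\text{in }\Omega,\\
z=0\text{ on }\gamma_-,\qquad z\cdot n=0\text{ on }\gamma_+ ,
\end{cases}
\end{equation}
for complex-valued $z,q$. We assume
\begin{equation}\label{S}\tag{S}
\text{\eqref{EV} has no solution }z,q\in H^1(\Omega)\text{ with }z\neq0\text{ and }\re\lambda\ge0 .
\end{equation}

$\bullet$ \textit{Norms and Compatibility.} Write $u=u_s+g+v$, and let $p$ be $P-p_s$ normalized to have mean zero. Then \eqref{NS} becomes
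\begin{equation}\label{v}
\p_tv+(u_s+g+v)\cdot\nabla v+v\cdot\nabla(u_s+g)-\nu\Delta v+\nabla p=h,\quad\dive v=0,\quad v|_{\p\Omega}=0,
\end{equation}
where
\[
h=h_0+\nu\Delta(u_s+g),\qquad h_0=f-\p_tg-(u_s+g)\cdot\nabla g-g\cdot\nabla u_s .
\]
Let $Z_0=\p_t$, and let $Z_1,\dots,Z_J$ be the vector fields tangent to $\p\Omega$ that are fixed in Section \ref{sec:norms}. For a word $Z^\alpha$ of length $|\alpha|$ in $Z_0,\dots,Z_J$ we write $z_\alpha=Z^\alpha z$. We denote the $L^2(\Omega)$ norm by $\norm{\cdot}$, and set
\[
d=\dist(x,\gamma_+),\qquad\mu=\sqrt\nu+\min\{1,d/\sqrt\nu\}.
\]
For a velocity $z$ and a pressure $q$, define
\begin{align*}
\cE_k&=\sum_{|\alpha|\le k}\big(\norm{z_\alpha}^2+\nu^2\norm{\nabla z_\alpha}^2\big),\\
\cD_k&=\sum_{|\alpha|\le k}\big(\norm{z_\alpha}^2+\nu\norm{\nabla z_\alpha}^2+\nu^3\norm{\nabla^2z_\alpha}^2+\norm{q_\alpha}_{H^{1/3}}^2\big)
+\sum_{|\beta|<k}\norm{\mu(\nabla z_\beta,\nabla q_\beta,\nu\nabla^2z_\beta)}^2,
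\end{align*}
and $\cN_k=\cE_k+\cD_{k-1}$. We measure the distance of a solution from $u_s+g$ by
\[
\tn{u(t)}=\cN_{12}(v,p)^{1/2}(t).
\]
At $t=0$ the time derivatives are computed from \eqref{v}, using the Leray projector $\PP$. A smooth divergence-free $u_0$ is \emph{compatible} if $\p_t^jv(0)$ vanishes on $\p\Omega$ for $0\le j\le12$.

We write $A\ls B$ for $A\le CB$, with $C$ depending only on $\Omega$ and $u_s$. In particular $C$ never depends on $\nu$ or on time. Since $\PP$ is bounded on each $H^k$, small data satisfy
\[
\tn{u(0)}\ls\norm{u_0-u_s}_{H^{25}}+\eps+\nu .
\]
The norm also allows outlet layers, for the profile $e^{-d/\nu}$ has size $O(1)$ in it.

Our main result is the following.

\begin{theorem}\label{th1}
Assume \eqref{F} and \eqref{S}. There are $\nu_0,\eps_0,\eps_1,\sigma>0$, depending only on $\Omega$ and $u_s$, such that the following holds whenever $0<\nu\le\nu_0$ and $\eps\le\eps_0$.

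(1) The system \eqref{NS} has exactly one smooth solution $U^\nu$ on $\R\times\bar\Omega$ with $\sup_t\tn{U^\nu(t)}\le\eps_1$. It satisfies $\sup_t\tn{U^\nu(t)}\ls\eps+\nu$. It is steady if $(f,g)$ is steady, and time periodic if $(f,g)$ is.

(2) If $u_0$ is compatible and $\tn{u(0)}\le\eps_0$, then the strong solution of \eqref{NS} with $u(0)=u_0$ is global and is smooth for $t>0$. Moreover,
\begin{align}
\sup_{t\ge0}\tn{u(t)}&\ls\tn{u(0)}+\eps+\nu,\label{bound}\\
\norm{u(t)-U^\nu(t)}_{L^\infty}&\ls e^{-\sigma t}\,\cN_4(u-U^\nu)^{1/2}(0).\label{decay}
\end{align}
\end{theorem}

Part (1) needs no compatibility condition. As an example, start from the steady state and apply any smooth disturbance of the force and of the boundary velocity, of size at most $\eps_0$, during $0\le t\le T$. The flow stays smooth however large the Reynolds number is. After time $T$ it returns to the steady state at the rate $\sigma$.

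In the language of transition thresholds, the admissible size of a compatible disturbance is $\nu^0$. For 3D Couette flow without inflow, the stability results in Sobolev spaces require size $\nu^{3/2}$ \cite{BGM} or $\nu$ \cite{WZ,CWZ}. With inflow, Guo and Yang \cite{GY} obtained the thresholds $\nu^{2/3}$ and $\nu^{5/6+}$ in a 2D channel, by weighted vorticity estimates. Their profiles vanish on the side walls, which is a difficulty absent here. To our knowledge, Theorem \ref{th1} is the first nonlinear stability theorem for the 3D Dirichlet inflow problem in which both the size of the disturbance and the decay rate are independent of $\nu$.

\subsection{Inviscid Limit for All Time}

The limiting problem is the Euler system with the boundary conditions of \cite{AKM,GKM}:
\begin{equation}\label{Euler}
\begin{cases}
\p_tu+u\cdot\nabla u+\nabla P=f,\quad\dive u=0\quad\text{in }\Omega,\\
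u=u_s+g\text{ on }\gamma_-,\qquad u\cdot n=(u_s+g)\cdot n\text{ on }\gamma_+ .
\end{cases}
\end{equation}
A smooth divergence-free $u_0$ is \emph{Euler compatible} if the fields $\p_t^jv(0)$, $0\le j\le12$, computed from \eqref{v} with $\nu=0$, are tangent to $\p\Omega$ and vanish on $\gamma_-$.

\begin{theorem}\label{th2}
Assume \eqref{F}, \eqref{S} and $\eps\le\eps_0$.

(1) The system \eqref{Euler} has exactly one solution $U^0$ with $\norm{U^0-u_s}_{W^{8,\infty}(\R\times\Omega)}\le\eps_1$. On $\gamma_+$ put $a=(u_s+g)\cdot n$ and $\beta=u_s+g-U^0$, and extend both as constants along the normals. Let $\chi_+$ be a fixed cutoff equal to $1$ near $\gamma_+$. Then, for $0<\nu\le\nu_0$,
\begin{equation}\label{limit}
\norm{U^\nu-U^0-\chi_+\beta e^{-ad/\nu}}_{L^\infty(\R\times\Omega)}\ls\nu .
\end{equation}

(2) If $u_0$ is Euler compatible and $\norm{u_0-u_s}_{H^{28}}\le\eps_0$, then \eqref{Euler} has a unique global Lipschitz solution $u^0$ with $u^0(0)=u_0$. It belongs to $W^{8,\infty}(\R_+\times\Omega)$, and $\norm{u^0(t)-U^0(t)}_{L^\infty}\ls e^{-\sigma t}$.

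(3) Let $u^\nu$ be solutions as in Theorem \ref{th1}(2) whose initial values converge in $L^2$ as $\nu\to0$. Then $\sup_{t\ge0}\norm{u^\nu(t)-u^0(t)}\to0$, where $u^0$ is the unique global Lipschitz solution of \eqref{Euler} with the limiting initial value.
\end{theorem}

By \eqref{limit}, $\sup_t\norm{U^\nu-U^0}\ls\sqrt\nu$, and this rate is attained unless $\beta\equiv0$. For steady data, the limits $t\to\infty$ and $\nu\to0$ commute.

The inviscid limit with permeable boundaries was studied by Alekseenko \cite{Al}, by Temam and Wang \cite{TW}, and by Gie, Hamouda and Temam \cite{GHT}. Mazzucato, Wang and Wei \cite{MWW} recently treated general domains and oblique boundary velocities. These works start from a given smooth Euler solution and prove convergence on a bounded time interval. Our boundary layer corrector is the one used in \cite{TW,GHT,MWW}.

\subsection{The Spectral Condition}

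Let $\cA_\nu z=\PP(u_s\cdot\nabla z+z\cdot\nabla u_s-\nu\Delta z)$, defined on divergence-free fields in $H^2\cap H^1_0$.

\begin{theorem}\label{th3}
(1) Assume \eqref{F}. Then \eqref{S} holds if and only if, for all small $\nu$ and all $\re\lambda\ge0$, the operator $\lambda+\cA_\nu$ is invertible and
\begin{equation}\label{res0}
\norm{(\lambda+\cA_\nu)^{-1}\PP F}\ls(1+|\lambda|)\norm{F}_{H^1}.
\end{equation}

(2) Let $\Omega=(0,L)\times\mathbb T^2$, let $\ell$ be the larger period, and let $u_s=(U(x_2,x_3),0,0)$ with $U>0$. There is an absolute constant $c_*>0$ such that \eqref{F} and \eqref{S} hold if
\begin{equation}\label{crit}
\norm{\nabla U}_{L^\infty}\le\max\Big\{\frac1{4L},\frac{c_*}{\ell}\Big\}\frac{(\min U)^2}{\max U}.
\end{equation}

(3) Let $\Omega=\{r_1<|x|<r_2\}$ with $0<r_1<r_2$, and let $u_s=\pm x/|x|^3$. Then \eqref{F} and \eqref{S} hold.
\end{theorem}

Thus every positive profile is covered in a short enough channel, and every flat enough profile is covered in channels of all lengths. The flows in (3) solve \eqref{NS} with $f=g=0$ for every $\nu$. Their strain is of order one, so the usual energy criterion for stability fails when $\nu$ is small.

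If the data in (2) are symmetric under the reflections $x_2\mapsto-x_2$ and $x_3\mapsto-x_3$, then so is the solution. It then describes a flow in a rectangular pipe with $u\cdot n=0$ and $\curl u\times n=0$ on the side walls. This is the square pipe setting of \cite{GW}. Theorem A.4 there proves stability for \eqref{Euler} when the pipe is narrow and $\nabla U$ is small in $W^{2,p}$. For more regular data, Theorem \ref{th2}(2) removes the narrowness and replaces that smallness by \eqref{crit}.

The spectral study of inviscid flows through a domain was developed in 2D by Morgulis and Yudovich \cite{MY}. Ilin and Morgulis \cite{IM} found that radial flow in a planar annulus is inviscidly stable but becomes unstable with enough swirl. So one should not expect \eqref{S} to follow from \eqref{F}. Our proof of (3) is a 3D analogue of their stability computation.

Two further ideas are borrowed. Conormal estimates uniform in $\nu$ were introduced for the Navier boundary condition by Masmoudi and Rousset \cite{MR}. The pairing of a high-order damping estimate with a spectral condition is familiar from compressible boundary layers \cite{GMWZ,NZ}. We do not treat impermeable no-slip walls, a large tangential mismatch $\beta$, or incompatible initial data.

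\section{Linearized Navier--Stokes System}

\subsection{Conormal Norms}\label{sec:norms}

Fix $\delta_0>0$ so small that $\Sigma_s=\{\dist(x,\p\Omega)=s\}$, $0\le s\le3\delta_0$, are smooth parallel surfaces. We call their union the \emph{collar}. In the collar, let $N$ be the unit normal to $\Sigma_s$ pointing downstream, so that $N=\pm n$ on $\gamma_\pm$. Put $\p_N=N\cdot\nabla$; then $\p_NN=0$. After shrinking $\delta_0$, we have $u_s\cdot N\ge2c_0>0$ in the collar. We always assume $\sqrt\nu\le\min\{1,\delta_0\}$.

Choose smooth divergence-free fields $Z_1,\dots,Z_J$ that
\begin{itemize}
\item are tangent to $\Sigma_s$ for $s\le\delta_0$,
\item span at least the tangent planes of $\Sigma_s$ for $s\le3\delta_0$,
\item span $\R^3$ wherever $\dist(x,\p\Omega)\ge2\delta_0$.
\end{itemize}
One can take the fields $\nabla\varphi\times e_i$, where $\varphi$ is smooth and equals $\dist(x,\p\Omega)$ in the collar, and add finitely many curls supported in $\{\dist(x,\p\Omega)>\delta_0\}$.

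For $i\ge1$, the field $Z_i$ acts on scalars by $Z_iq=Z_i\cdot\nabla q$ and on vector fields by $Z_iz=Z_i\cdot\nabla z-z\cdot\nabla Z_i$. These operations preserve the conditions $\dive z=0$, $z|_{\p\Omega}=0$ and $\int_\Omega q=0$. We write $\nabla^{\le1}\phi=(\phi,\nabla\phi)$ and
\[
|\phi|_k^2=\sum_{|\alpha|\le k}\norm{\phi_\alpha}^2+\sum_{|\beta|<k}\norm{\mu\nabla\phi_\beta}^2,\qquad
\norm{\phi}_*=\norm{\phi}+\sup_{0\le s\le3\delta_0}\norm{\phi}_{L^2(\Sigma_s)} .
\]
Note that $|z|_k^2+|q|_k^2\le\cD_k$ and $\cE_k\le\cD_k$.

\begin{lemma}\label{elem}
Uniformly in $\nu$,
\begin{align}
&\norm{\phi/\mu}\ls\norm{\phi}+\sqrt\nu\norm{\nabla\phi}\qquad\text{if }\phi|_{\gamma_+}=0,\label{hardy}\\
&\norm{\phi/\mu}\ls\norm{\phi}_*\ls\min\big\{\norm{\phi}_{H^{2/3}},\ \norm{\phi}^{1/2}\norm{\phi}_{H^1}^{1/2},\ |\phi|_1\big\},\label{star}\\
&\norm{\phi}_{L^\infty}\ls|\phi|_3,\qquad
\nu\norm{\nabla\phi}_{L^\infty}\ls\sum_{|\alpha|\le2}\big(\nu^{1/2}\norm{\phi_\alpha}_{H^1}+\nu^{3/2}\norm{\phi_\alpha}_{H^2}\big),\label{sup}\\
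&\norm{\mu\,\phi\,\nabla^{\le1}\psi}\ls\min\{|\phi|_3|\psi|_1,\ |\phi|_1|\psi|_3\}.\label{prod}
\end{align}
\end{lemma}

\begin{proof}
We have $1/\mu\le1+\sqrt\nu/(\nu+d)$. Hardy's inequality therefore gives \eqref{hardy}. The same bound shows that the integral of $\mu^{-2}$ along each normal segment of the collar is bounded. This gives the first inequality in \eqref{star}. It also gives $\norm{\phi}_*\ls|\phi|_1$, by integrating $\p_N\phi$ and using the Cauchy--Schwarz inequality. The other two bounds in \eqref{star} are trace inequalities.

The embedding $H^2\subset L^\infty$, on each $\Sigma_s$ and on $\{\dist(x,\p\Omega)\ge2\delta_0\}$, gives $\norm{\phi}_{L^\infty}\ls\sum_{|\alpha|\le2}\norm{\phi_\alpha}_*$. Applying this to $\phi$ and to $\nabla\phi$, and using \eqref{star}, proves \eqref{sup}.

The first bound in \eqref{prod} follows from \eqref{sup}. For the second, on each $\Sigma_s$ put $\phi$ in $L^2$ and $\nabla^{\le1}\psi$ in $L^\infty$. Do the same outside the collar. The result is $\norm{\phi}_*\sum_{|\alpha|\le2}\norm{\mu\nabla^{\le1}\psi_\alpha}\ls|\phi|_1|\psi|_3$.
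\end{proof}

\subsection{Dissipation for the Oseen System}

Consider
\begin{equation}\label{oseen}
\p_tz+u\cdot\nabla z-\nu\Delta z+\nabla q=H,\qquad\dive z=0,\qquad z|_{\p\Omega}=0,\qquad\int_\Omega q=0,
\end{equation}
where $u=u_s+b$ and
\begin{equation}\label{b}
\dive b=0,\qquad\norm{b}_{L^\infty}\le\delta,\qquad\norm{\mu^2\nabla b}_{L^\infty}\le1 .
\end{equation}
We take $\delta$ so small that $u\cdot\nabla\theta\ge1/2$ in $\Omega$ and $u\cdot N\ge c_0$ in the collar.

We first isolate the normal derivatives. Define the function
\[
K=\sum_{|\alpha|\le1}|z_\alpha|+|H|+\sum_{i\ge1}\big(|Z_iq|+\nu|\nabla Z_iz|\big)+\nu|\nabla z| .
\]

\begin{lemma}\label{normal}
Let $(z,q)$ solve \eqref{oseen}, with $|u|\ls1$. Then $|\nabla q|\ls K$ in $\Omega$, and $|\nabla z|+\nu|\nabla^2z|\ls K$ wherever $\dist(x,\p\Omega)\ge2\delta_0$. In the collar,
\begin{equation}\label{ode}
(u\cdot N)\p_Nz-\nu\p_N^2z=G,\qquad|G|\ls K,
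\end{equation}
and $|\nabla z|\ls|\p_Nz|+K$, $\nu|\nabla^2z|\ls\nu|\p_N^2z|+K$.
\end{lemma}

\begin{proof}
Where the $Z_i$ span $\R^3$, the claims are immediate. In the collar, every derivative is a smooth combination of $\p_N$ and the $Z_i\cdot\nabla$. This gives the last two bounds, as well as
\[
\nu\Delta z=\nu\p_N^2z+O(K),\qquad u\cdot\nabla z=(u\cdot N)\p_Nz+O(K).
\]
The condition $\dive z=0$ expresses $N\cdot\p_Nz$ through the $Z_i\cdot\nabla z$. Hence $N\cdot\p_Nz=O(K)$, and one more differentiation gives $\nu N\cdot\p_N^2z=O(K)$. The $N$ component of \eqref{oseen} now yields $\p_Nq=O(K)$. Thus $\nabla q=O(K)$, and \eqref{ode} follows.
\end{proof}

For $A\ge1$ we define the weight and the weighted norm
\[
w=e^{-A\theta}\le1,\qquad\norm{\phi}_w=\norm{\sqrt w\,\phi}.
\]

\begin{lemma}\label{basic}
Assume \eqref{F} and \eqref{b}. If $\nu$ is small and $\nu A^2\le1$, then solutions of \eqref{oseen} satisfy
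\begin{align}
&\nu^2\frac{d}{dt}\norm{\nabla z}^2+c\big(\nu^3\norm{\nabla^2z}^2+\norm{q}_{H^{1/3}}^2\big)\le C\big(\norm{z}^2+\nu\norm{\nabla z}^2+\norm{\mu H}^2\big),\label{a}\\
&\frac{d}{dt}\norm{z}_w^2+\Big(\frac A2-C\Big)\norm{z}_w^2+\nu\norm{\nabla z}_w^2\le C\norm{\mu H}_w^2+C_A\norm{q}_{H^{1/3}}\norm{z}_{H^{-1/3}},\label{bb}\\
&\norm{\mu(\nabla z,\nabla q,\nu\nabla^2z)}_w^2\le C\big(\norm{\mu K}_w^2+\nu\norm{\nabla z}^2\big),\label{c}\\
&\norm{\p_tz}_{H^{-1}}\le C\big(\norm{z}+\nu\norm{\nabla z}+\norm{q}+\norm{\mu H}\big).\label{d}
\end{align}
The constants $c,C>0$ do not depend on $A$.
\end{lemma}

\begin{proof}
$\bullet$ \textit{Proof of \eqref{a}.} Multiply \eqref{oseen} by $2\nu\p_tz$. Since $\nu\le\mu^2$,
\[
\nu\norm{\p_tz}^2+\nu^2\frac{d}{dt}\norm{\nabla z}^2\le C\big(\nu\norm{\nabla z}^2+\norm{\mu H}^2\big).
\]
The $H^2$ estimate for the Stokes system \cite{Tbook} gives $\nu\norm{\nabla^2z}\ls\norm{\p_tz}+\norm{\nabla z}+\norm{H}$. Hence
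\begin{equation}\label{stokes}
\nu^3\norm{\nabla^2z}^2\ls\nu\norm{\p_tz}^2+\nu\norm{\nabla z}^2+\norm{\mu H}^2 .
\end{equation}

We estimate the pressure by duality. Given a smooth $\psi$, let $\phi$ be the mean-zero solution of $-\Delta\phi=\psi-|\Omega|^{-1}\int\psi$ with $\p_n\phi=0$. The solution map is bounded from $(H^1)'$ to $H^1$ and from $L^2$ to $H^2$. Interpolation \cite{LM} gives $\norm{\phi}_{H^{5/3}}\ls\norm{\psi}_{H^{-1/3}}$; recall that $H^{-1/3}$ is the dual of $H^{1/3}(\Omega)$. By \eqref{star}, $\norm{\nabla\phi}_*\ls\norm{\psi}_{H^{-1/3}}$.

Both $u$ and $z$ are divergence free, and $z$ vanishes on $\p\Omega$. Therefore
\[
\int\p_tz\cdot\nabla\phi=0,\qquad
\int(u\cdot\nabla z)\cdot\nabla\phi=-\int u_jz_i\p_{ij}\phi=\int(z\cdot\nabla u)\cdot\nabla\phi .
\]
Using also $\Delta z=-\curl\curl z$, we obtain
\[
\int q\psi=\int\nabla q\cdot\nabla\phi=\int(H-z\cdot\nabla u)\cdot\nabla\phi-\nu\int_{\p\Omega}(n\times\curl z)\cdot\nabla\phi .
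\]
By \eqref{b}, $\norm{\mu\,z\cdot\nabla u}\ls\norm{z/\mu}$. It follows from \eqref{hardy} and \eqref{star} that
\begin{align*}
\norm{q}_{H^{1/3}}&\ls\norm{\mu H}+\norm{z/\mu}+\nu\norm{\nabla z}_*\\
&\ls\norm{\mu H}+\norm{z}+\nu^{1/2}\norm{\nabla z}+\nu^{3/2}\norm{\nabla^2z}.
\end{align*}
Together with \eqref{stokes} and the first inequality, this proves \eqref{a}.

$\bullet$ \textit{Proof of \eqref{bb}.} Multiplication by $2wz$ gives
\[
\frac{d}{dt}\norm{z}_w^2+A\int w(u\cdot\nabla\theta)|z|^2+2\nu\norm{\nabla z}_w^2=\nu\int\Delta w\,|z|^2+2\int wH\cdot z+2\int q\,z\cdot\nabla w .
\]
Here $\nu|\Delta w|\le Cw$, and the last term is at most $C_A\norm{q}_{H^{1/3}}\norm{z}_{H^{-1/3}}$. Applying \eqref{hardy} to $\sqrt w\,z$ and using $\nu A^2\le1$, we get $\norm{z/\mu}_w\le C(\norm{z}_w+\sqrt\nu\norm{\nabla z}_w)$. Hence
\[
2\int wH\cdot z\le\nu\norm{\nabla z}_w^2+\norm{z}_w^2+C\norm{\mu H}_w^2 .
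\]

$\bullet$ \textit{Proof of \eqref{c}.} Let $\rho=\min\{1,d/\sqrt\nu\}$. Let $\zeta$ be a cutoff supported in the collar and equal to $1$ where $\dist(x,\p\Omega)\le2\delta_0$. Multiply \eqref{ode} by $w\rho^2\zeta^2\p_Nz$. The viscous term equals
\[
\frac\nu2\int\dive(w\rho^2\zeta^2N)\,|\p_Nz|^2+\frac\nu2\int_{\gamma_-}w|\p_Nz|^2 .
\]
The inlet term has a good sign, and there is no outlet term because $\rho=0$ on $\gamma_+$. Moreover,
\[
\nu|\dive(w\rho^2\zeta^2N)|\le Cw(\nu A\rho^2\zeta^2+\sqrt\nu\,\rho\zeta^2+\nu)\le\frac{c_0}{2}w\rho^2\zeta^2+C\nu w
\]
for small $\nu$. Thus $\norm{\rho\zeta\p_Nz}_w^2\le C(\norm{\mu K}_w^2+\nu\norm{\nabla z}^2)$. Since $\mu=\rho+\sqrt\nu$, the same bound holds for $\mu\zeta\p_Nz$. Equation \eqref{ode} then controls $\mu\zeta\,\nu\p_N^2z$, and Lemma \ref{normal} controls all the remaining terms.

$\bullet$ \textit{Proof of \eqref{d}.} Test \eqref{oseen} against $\phi\in H^1_0$ and integrate by parts. The term with $H$ is bounded by $\norm{\mu H}\norm{\phi/\mu}\ls\norm{\mu H}\norm{\phi}_{H^1}$.
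\end{proof}

\subsection{Higher Order Dissipation}

Let $M(x)$ be a fixed smooth matrix. For the linearization about $u_s$ it is given by $Mz=z\cdot\nabla u_s$. Consider
\begin{equation}\label{L}
\p_tz+(u_s+b)\cdot\nabla z+Mz-\nu\Delta z+\nabla q=F,\quad\dive z=0,\quad z|_{\p\Omega}=0,\quad\int_\Omega q=0 .
\end{equation}
In an estimate of order $k$ we assume, with no quantitative bound, that for $0\le j\le k$
\begin{equation}\label{reg}
\p_t^jz\in H^1_tH^{k-j}\cap L^2_tH^{k+2-j},\qquad\p_t^jq\in L^2_tH^{k+1-j}.
\end{equation}
The forcing and the commutators with $b$ are collected in
\[
R_\alpha=Z^\alpha F-\big\{Z^\alpha(b\cdot\nabla z)-b\cdot\nabla z_\alpha\big\},\qquad
\cR_k=\sum_{|\alpha|\le k}\norm{\mu R_\alpha}^2 .
\]

\begin{proposition}\label{damp}
Assume \eqref{F} and \eqref{b}, and let $0\le k\le12$. For small $\nu$ there is a quadratic functional $\tilde\cE_k$, with $\cE_k\ls\tilde\cE_k\ls\cE_k$, such that solutions of \eqref{L} satisfy
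\begin{equation}\label{damping}
\frac{d}{dt}\tilde\cE_k+\cD_k\le C\big(\norm{z}_{H^{-1}}^2+\cR_k\big).
\end{equation}
\end{proposition}

The proof uses neither \eqref{S} nor the Euler equation for $u_s$. It therefore applies to the reversed field $-u_s$ as well, with $\gamma_+$ and $\gamma_-$ exchanged.

\begin{proof}
The pair $(z_\alpha,q_\alpha)$ solves \eqref{oseen} with some forcing $H_\alpha$. The commutators of $Z_i$ with $u_s\cdot\nabla$, $\nabla$ and $\Delta$ are differential operators of orders $1$, $1$ and $2$. Hence $H_\alpha-R_\alpha$ is a linear combination, with fixed smooth coefficients, of
\[
z_\beta\quad(|\beta|\le|\alpha|)\qquad\text{and}\qquad\nabla z_\beta,\ \nabla q_\beta,\ \nu\nabla^2z_\beta\quad(|\beta|<|\alpha|).
\]
Fix $0\le j\le k$, and put
\[
X_j=\sum_{|\alpha|\le j}\norm{z_\alpha}_w^2,\qquad
Y_j=\sum_{|\beta|<j}\norm{\mu(\nabla z_\beta,\nabla q_\beta,\nu\nabla^2z_\beta)}_w^2,\qquad
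\cD_{-1}=\norm{z}_{H^{-1}}^2 .
\]
With $C$ independent of $A$, we have
\begin{equation}\label{Ha}
\sum_{|\alpha|\le j}\norm{\mu H_\alpha}_w^2\le C(X_j+Y_j+\cR_j).
\end{equation}
The same computation without the weight gives $\norm{\mu H_\alpha}^2\ls\cD_j+\cR_j$ for $|\alpha|\le j$.

\textit{Step 1. Compact terms.} For $|\beta|<j$ and $i\ge1$ we have $\norm{Z_iq_\beta}_{H^{-1}}^2\ls\cD_{j-1}$. We also have
\[
\norm{z_\alpha}_{H^{-1}}^2\ls\cD_{j-1}+\cR_j\qquad(|\alpha|\le j).
\]
This is clear if $\alpha$ is empty or if the last derivative applied is spatial. If $z_\alpha=\p_tz_\beta$, it follows from \eqref{d} for $z_\beta$.

The embeddings $H^{1/3}\subset L^2$ and $L^2\subset H^{-1/3}$ are compact. So for every $\eta>0$,
\[
\norm{\phi}\le\eta\norm{\phi}_{H^{1/3}}+C_\eta\norm{\phi}_{H^{-1}},\qquad
\norm{\phi}_{H^{-1/3}}\le\eta\norm{\phi}+C_\eta\norm{\phi}_{H^{-1}} .
\]
Consequently, for every $\eta>0$,
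\begin{equation}\label{compact}
\sum_{|\beta|<j,\ i\ge1}\norm{Z_iq_\beta}^2+C_A\sum_{|\alpha|\le j}\norm{q_\alpha}_{H^{1/3}}\norm{z_\alpha}_{H^{-1/3}}\le\Theta_j,
\end{equation}
where
\[
\Theta_j=(\eta+\nu)\cD_j+C_{\eta,A}(\cD_{j-1}+\cR_j),\qquad C_{\eta,A}\ge1.
\]

\textit{Step 2. Choice of the weight.} Apply \eqref{c} to $z_\beta$ for $|\beta|<j$. We use \eqref{Ha} at order $j-1$, together with
\[
Y_{j-1}\le\cD_{j-1},\qquad\nu\norm{\nabla z_\beta}^2\le\cD_{j-1},\qquad\nu^2\norm{\nabla Z_iz_\beta}^2\le\nu\cD_j .
\]
By \eqref{compact}, the result is
\begin{equation}\label{Y}
Y_j\le C(X_j+\Theta_j),
\end{equation}
with $C$ independent of $A$ and $\eta$. For $j=0$ this is trivial, as $Y_0=0$. Now sum \eqref{bb} over $|\alpha|\le j$ and insert \eqref{Ha}, \eqref{compact} and \eqref{Y}:
\begin{equation}\label{X}
\frac{d}{dt}X_j+\Big(\frac A2-C\Big)X_j+\nu\sum_{|\alpha|\le j}\norm{\nabla z_\alpha}_w^2\le C\Theta_j .
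\end{equation}
We fix $A$ so that $A/2-C\ge1$ for all $j\le12$. From now on the weighted and unweighted norms are equivalent.

\textit{Step 3. Closing.} Add to \eqref{X} a small multiple $\kappa$ of \eqref{Y} and of \eqref{a}, the latter summed over $|\alpha|\le j$. For $E_j=X_j+\kappa\nu^2\sum_{|\alpha|\le j}\norm{\nabla z_\alpha}^2$ we obtain
\[
\frac{d}{dt}E_j+c\cD_j\le C\Theta_j,
\]
where $\kappa$, $c$ and $C$ do not depend on $\eta$. Choosing $\eta$ and $\nu$ small gives
\[
\frac{d}{dt}E_j+\frac c2\cD_j\le C(\cD_{j-1}+\cR_j),\qquad0\le j\le k .
\]
A linear combination of these inequalities, with coefficients that decrease fast enough in $j$, proves \eqref{damping}.
\end{proof}

\subsection{Resolvent Estimate and Decay}

We now take $Mz=z\cdot\nabla u_s$. For $F\in H^1(\Omega)$ put
\[
\langle F\rangle_\lambda^2=(1+|\lambda|^2)\norm{\mu F}^2+\sum_{i\ge1}\norm{\mu Z_iF}^2 .
\]

\begin{proposition}\label{resolvent}
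Assume \eqref{F} and \eqref{S}. There are $\sigma,\nu_0>0$ such that, for $\nu\le\nu_0$ and $\re\lambda\ge-2\sigma$, the operator $\lambda+\cA_\nu$ is invertible and
\begin{equation}\label{res}
\norm{(\lambda+\cA_\nu)^{-1}\PP F}\ls\langle F\rangle_\lambda .
\end{equation}
\end{proposition}

\begin{proof}
Let $(\lambda+\cA_\nu)z=\PP F$, with pressure $q$. Then $z\in H^3$ and $q\in H^2$. Apply Proposition \ref{damp}, with $k=1$ and $b=0$, to the real and imaginary parts of $e^{\lambda t}(z,q)$, and add the results. This gives
\[
2\re\lambda\ \tilde\cE_1+\cD_1\le C\big(\norm{z}_{H^{-1}}^2+\langle F\rangle_\lambda^2\big),
\]
where $Z_0$ acts as multiplication by $\lambda$. Since $\tilde\cE_1\ls\cD_1$, there is $\sigma_0>0$ such that
\begin{equation}\label{garding}
(1+|\lambda|^2)\norm{z}^2+\norm{\mu\nabla z}^2+\norm{q}^2\ls\norm{z}_{H^{-1}}^2+\langle F\rangle_\lambda^2\qquad(\re\lambda\ge-\sigma_0).
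\end{equation}

We claim that $\norm{z}\ls\langle F\rangle_\lambda$ for suitable $\sigma$ and $\nu_0$. Otherwise there are sequences with
\[
\nu_l\to0,\qquad\re\lambda_l\ge-1/l,\qquad\norm{z_l}=1,\qquad\langle F_l\rangle_{\lambda_l}\to0 .
\]
By \eqref{garding}, the quantities $\lambda_l$, $\norm{\mu\nabla z_l}$ and $\norm{q_l}$ are bounded, while $\norm{z_l}_{H^{-1}}$ stays away from zero. Along a subsequence, $\lambda_l\to\lambda$ with $\re\lambda\ge0$, and $(z_l,q_l)\rightharpoonup(z,q)$ in $L^2$. The convergence of $z_l$ is strong in $H^{-1}$, so $z\ne0$.

We have $\mu\ge1$ on $\{d\ge\sqrt{\nu_l}\}$. Hence $z\in H^1(\Omega)$, and $z_l\rightharpoonup z$ in $H^1$ near $\gamma_-$. In particular $z=0$ on $\gamma_-$. The identity $\int z_l\cdot\nabla\phi=0$, valid for all $\phi\in H^1$, passes to the limit. It gives $\dive z=0$ and $z\cdot n=0$ on $\p\Omega$. Finally, the equation in \eqref{EV} holds in distributions, so $q\in H^1$. This contradicts \eqref{S}.

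The claim excludes eigenvalues with $\re\lambda\ge-2\sigma$. Since $\cA_\nu$ has compact resolvent, $\lambda+\cA_\nu$ is invertible there, and \eqref{res} follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th3}(1)]
Proposition \ref{resolvent} shows that \eqref{S} implies \eqref{res0}. Conversely, assume \eqref{res0}, and let $z,q\in H^1$ solve \eqref{EV} with $\re\lambda\ge0$. Put $\phi_\nu=(\bar\lambda+\cA_\nu^*)^{-1}z$. By \eqref{res0} and duality, $\phi_\nu$ is bounded in $H^{-1}$.

The adjoint system has the form \eqref{L}, with $-u_s$ and $M^T$ in place of $u_s$ and $M$. So \eqref{garding} holds for it, with $\gamma_\pm$ exchanged. Passing to the limit as above, we find $\phi,\pi\in H^1$ with
\[
\bar\lambda\phi-u_s\cdot\nabla\phi+M^T\phi+\nabla\pi=z,\quad\dive\phi=0,\quad\phi|_{\gamma_+}=0,\quad\phi\cdot n|_{\gamma_-}=0 .
\]
Take the inner product with $z$. On each component of $\p\Omega$, either $z$ or $\phi$ vanishes, so no boundary term appears:
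\[
\norm{z}^2=\int(\lambda z+u_s\cdot\nabla z+Mz)\cdot\bar\phi=-\int\nabla q\cdot\bar\phi=0 .\qedhere
\]
\end{proof}

\begin{theorem}\label{linear}
Assume \eqref{F} and \eqref{S}. There are $\sigma,\delta,\nu_0>0$ such that, if \eqref{b} holds, $\nu\le\nu_0$ and $2\le k\le12$, every solution of \eqref{L} on $[0,T]$ satisfies
\begin{equation}\label{main}
e^{2\sigma T}\cN_k(T)+\int_0^Te^{2\sigma t}\cD_k\,dt\ls\cN_k(0)+\int_0^Te^{2\sigma t}\cR_k\,dt .
\end{equation}
\end{theorem}

\begin{proof}
Decrease $\sigma$ so that $4\sigma\tilde\cE_k\le\cD_k$. Multiply \eqref{damping} by $e^{2\sigma t}$ and integrate:
\begin{equation}\label{int}
e^{2\sigma T}\cE_k(T)+\int_0^Te^{2\sigma t}\cD_k\ls\cE_k(0)+\int_0^Te^{2\sigma t}\big(\norm{z}^2+\cR_k\big).
\end{equation}
Let $T_1=\min\{1,T\}$. Gronwall's inequality in \eqref{damping} also gives
\begin{equation}\label{short}
\int_0^{T_1}\cD_k\ls\cE_k(0)+\int_0^{T_1}\cR_k .
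\end{equation}

It remains to estimate $\norm{z}$. Let $\chi(t)$ be smooth, with $\chi=0$ for $t\le0$ and $\chi=1$ for $t\ge1$. On $[0,T]$,
\[
(\p_t+\cA_\nu)(\chi z)=\PP\Phi,\qquad\Phi=\chi(F-b\cdot\nabla z)+\chi'z .
\]
Extend $\Phi$ by zero for $t<0$, and by $\Phi(T+s)=(1-\chi(s))\Phi(T-s)$ for $s>0$. For $|\alpha|\le1$ we have $Z^\alpha(F-b\cdot\nabla z)=R_\alpha-b\cdot\nabla z_\alpha$ and $\norm{\mu\,b\cdot\nabla z_\alpha}^2\le\delta^2\cD_2$. Therefore
\[
I:=\sum_{|\alpha|\le1}\int_0^\infty e^{2\sigma t}\norm{\mu Z^\alpha\Phi}^2\ls\int_0^{T_1}\cD_1+\int_0^Te^{2\sigma t}\big(\cR_1+\delta^2\cD_2\big).
\]

Let $y$ solve $(\p_t+\cA_\nu)y=\PP\Phi$ on $[0,\infty)$ with $y(0)=0$. Then $y=\chi z$ on $[0,T]$. For fixed $\nu$, $y$ grows at most exponentially. So for large $\re\lambda$ its Laplace transform is
\[
\hat y(\lambda)=(\lambda+\cA_\nu)^{-1}\PP\hat\Phi(\lambda).
\]
The function $\hat\Phi$ is entire, since $\Phi$ has compact support in time. By Proposition \ref{resolvent}, $\hat y$ extends holomorphically to $\re\lambda>-2\sigma$. As $\Phi(0)=0$, the transform of $\p_t\Phi$ is $\lambda\hat\Phi$. Thus \eqref{res} and Plancherel's theorem give
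\[
\sup_{r\ge-\sigma}\int_\R\norm{\hat y(r+i\tau)}^2d\tau\ls I .
\]
By the Paley--Wiener theorem, $\int_0^\infty e^{2\sigma t}\norm{y}^2\ls I$. With \eqref{short}, we conclude that
\[
\int_0^Te^{2\sigma t}\norm{z}^2\ls\cE_k(0)+\int_0^Te^{2\sigma t}\big(\cR_k+\delta^2\cD_2\big).
\]
Insert this into \eqref{int}. The last term is absorbed if $\delta$ is small. Finally, $\p_t=Z_0$ implies $\frac{d}{dt}(e^{2\sigma t}\cD_{k-1})\ls e^{2\sigma t}\cD_k$, which gives the bound on $\cD_{k-1}(T)$.
\end{proof}

\section{3D Incompressible Navier--Stokes System}

In this section and the next we assume \eqref{F} and \eqref{S}.

\subsection{Nonlinear Estimates}

For $i\ge1$,
\[
Z_i(b\cdot\nabla z)=b\cdot\nabla Z_iz+(Z_ib)\cdot\nabla z+b_jz_l\,\p_{jl}Z_i .
\]
By induction, $Z^\alpha(b\cdot\nabla z)-b\cdot\nabla z_\alpha$ is a sum, with fixed smooth coefficients, of products
\begin{equation}\label{type1}
b_\beta\,\nabla^{\le1}z_\gamma,\qquad|\beta|+|\gamma|\le|\alpha|,\quad|\gamma|<|\alpha| .
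\end{equation}
Likewise, $Z^\alpha(z\cdot\nabla b)$ is a sum of products
\begin{equation}\label{type2}
z_\beta\,\nabla^{\le1}b_\gamma,\qquad|\beta|+|\gamma|\le|\alpha| .
\end{equation}
We measure coefficients by
\[
[b]_k=|b|_k+\norm{\mu^2\nabla b}_{L^\infty}.
\]
When all the derivatives fall on the first factor, we use the following consequence of \eqref{hardy} and \eqref{sup}:
\begin{equation}\label{top}
\norm{\mu\,z_\beta\nabla^{\le1}b}\le\norm{z_\beta/\mu}\norm{\mu^2\nabla^{\le1}b}_{L^\infty}\ls[b]_3\,\cD_{|\beta|}(z)^{1/2}.
\end{equation}
This is how the gradient of size $1/\nu$ in the layer is absorbed.

\begin{proposition}\label{global}
There is $\eps_2>0$ with the following property. Let $\nu\le\nu_0$. Let $g$ and $h$ be arbitrary smooth fields with $\dive g=0$, and let $v(0)$ be compatible for \eqref{v}. If
\[
\norm{g}_{W^{13,\infty}}+\norm{h}_{W^{12,\infty}}+\cN_{12}(0)^{1/2}\le\eps_2,
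\]
then the strong solution of \eqref{v} is global, and
\begin{align}
&\sup_{t\ge0}\big(\cN_{12}^{1/2}+[v]_{11}\big)\ls\cN_{12}(0)^{1/2}+\norm{h}_{W^{12,\infty}},\label{gl1}\\
&|\nabla v|\ls\big(\cD_4^{1/2}+\norm{h}_{L^\infty}\big)\big(1+\nu^{-1}e^{-c_0d/\nu}\big).\label{gl2}
\end{align}
\end{proposition}

\begin{proof}
We use the classical theory for fixed $\nu>0$ \cite{Tbook,T82}. There is a unique maximal strong solution. It is smooth for $t>0$, and it continues as long as $\norm{\nabla v}$ stays bounded. The compatibility conditions give $\p_t^jv\in L^2_tH^{26-2j}$ for $j\le13$, up to $t=0$, with the corresponding regularity of $p$. So \eqref{reg} holds with $k=12$, and $\cN_{12}$ is continuous in time. Suppose that $\cN_{12}\le\eta^2$ on $[0,T]$, where $\eta$ is a small constant.

\textit{Step 1. Pointwise gradient bound.} By \eqref{sup}, $\norm{v}_{L^\infty}\ls\eta$. Hence $u=u_s+g+v$ satisfies $u\cdot N\ge c_0$ in the collar. Apply Lemma \ref{normal} with $z=v$ and $H=h-v\cdot\nabla(u_s+g)$. By \eqref{sup},
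\[
\norm{K}_{L^\infty}\ls\cD_4^{1/2}+\norm{h}_{L^\infty}=:K_0 .
\]
Equation \eqref{ode} is a first order ODE for $\p_Nv$ on each normal segment of the collar. We integrate it backward from the downstream end $x_e$ of the segment:
\[
|\p_Nv(x)|\le e^{-c_0|x-x_e|/\nu}|\p_Nv(x_e)|+c_0^{-1}\norm{G}_{L^\infty}.
\]
Near the inlet, $x_e\in\Sigma_{3\delta_0}$, and there $|\nabla v|\ls K_0$ by Lemma \ref{normal}. Near the outlet, $x_e\in\gamma_+$, and there $\nu|\nabla v|\le K\ls K_0$. This proves \eqref{gl2} on $[0,T]$. Since
\[
\mu^2\nu^{-1}e^{-c_0d/\nu}\ls(1+d^2/\nu^2)e^{-c_0d/\nu}\ls1,
\]
we obtain
\begin{equation}\label{coef}
[v]_{11}\ls\cD_{11}^{1/2}+\norm{h}_{L^\infty}\ls\eta+\eps_2 .
\end{equation}

\textit{Step 2. Energy estimate.} Equation \eqref{v} is \eqref{L} with $b=g+v$ and $F=h-v\cdot\nabla g$. Condition \eqref{b} holds by \eqref{coef}. In $R_\alpha$, $|\alpha|\le12$, the terms containing $g$ have $\mu$-weighted norm $\ls\eps_2|v|_{12}$. The quadratic terms are $v_\beta\nabla^{\le1}v_\gamma$ with $|\beta|+|\gamma|\le12$ and $|\gamma|\le11$. Their $\mu$-weighted norms are bounded as follows.
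\begin{itemize}
\item If $|\beta|\le8$, by $|v|_{11}|v|_{12}$, using the first bound in \eqref{prod}.
\item If $9\le|\beta|\le11$, by $|v|_{12}|v|_6$, using the second bound in \eqref{prod}.
\item If $|\beta|=12$, by $[v]_3\cD_{12}^{1/2}$, using \eqref{top}.
\end{itemize}
Therefore
\[
\cR_{12}\ls\norm{h}_{W^{12,\infty}}^2+(\eta+\eps_2)^2\cD_{12}.
\]
Fix $\eta$ so small that, for $\eps_2\le\eta$, the last term is absorbed in \eqref{main}. Then
\[
\cN_{12}(T)\ls\cN_{12}(0)+\norm{h}_{W^{12,\infty}}^2 .
\]
If $\eps_2$ is small enough, this gives $\cN_{12}(T)\le\eta^2/2$. By continuity the bound holds on the whole maximal interval. It controls $\nu\norm{\nabla v}$, so that interval is $[0,\infty)$.
\end{proof}

\begin{lemma}\label{diff}
There is $\delta_1>0$ with the following property. Let $u$ and $u'$ solve the Navier--Stokes system on $[t_0,t]$, with the same viscosity $\nu\le\nu_0$ and the same boundary values, and with forces that differ by $r$. Assume that $u-u'$ satisfies \eqref{reg} with $k=4$, and that $[u-u_s]_7+[u'-u_s]_7\le\delta_1$ on $[t_0,t]$. Then
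\[
\norm{(u-u')(t)}_{L^\infty}^2\ls\cN_4(u-u')(t)\ls e^{-2\sigma(t-t_0)}\cN_4(u-u')(t_0)+\sup_{[t_0,t]}\sum_{|\alpha|\le4}\norm{\mu r_\alpha}^2 .
\]
\end{lemma}

\begin{proof}
The difference $z=u-u'$ solves \eqref{L} with $b=u-u_s$ and $F=r-z\cdot\nabla b'$, where $b'=u'-u_s$. Let $|\alpha|\le4$. By \eqref{prod}, the products \eqref{type1} have $\mu$-weighted norm $\ls|b|_7|z|_4$. The products \eqref{type2}, with $b'$ in place of $b$, are $\ls|z|_4|b'|_7$ if $|\beta|\le3$. They are $\ls[b']_3\cD_4^{1/2}$ if $|\beta|=4$, by \eqref{top}. Thus
\[
\cR_4\ls\sum_{|\alpha|\le4}\norm{\mu r_\alpha}^2+\delta_1^2\cD_4 .
\]
Theorem \ref{linear} gives the second inequality, and \eqref{sup} gives the first.
\end{proof}

\subsection{Global Stability}

\begin{proof}[\bf Proof of Theorem \ref{th1}]
We have $\norm{h}_{W^{12,\infty}}\ls\eps+\nu$. First choose $\eps_1$ small, and then $\eps_0$ and $\nu_0$ small compared with $\eps_1$. By \eqref{coef}, we may then apply Lemma \ref{diff} to any two solutions whose norms $\tn{\cdot}$ stay below $\eps_1$.

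\textit{Step 1. Construction of $U^\nu$.} For $l\in\mathbb N$, let $v^l$ solve \eqref{v} with $h$ replaced by $\chi(t+l)h$ and with $v^l=0$ for $t\le-l$. Here $\chi$ is the cutoff in the proof of Theorem \ref{linear}. These data are compatible. By Proposition \ref{global}, $\sup_t\cN_{12}(v^l)^{1/2}\ls\eps+\nu$.

If $l'>l$, then $u_s+g+v^l$ and $u_s+g+v^{l'}$ both solve \eqref{NS} for $t\ge1-l$. Lemma \ref{diff} gives
\[
\cN_4(v^l-v^{l'})(t)\ls e^{-2\sigma(t+l)}\qquad(t\ge1-l).
\]
So $v^l$ converges locally uniformly in time. The limit defines a strong, hence smooth, solution $U^\nu$ on $\R\times\bar\Omega$. The bound on $\tn{U^\nu}$ follows by weak lower semicontinuity.

\textit{Step 2. Uniqueness.} Apply Lemma \ref{diff} to two solutions with norm at most $\eps_1$, and let $t_0\to-\infty$. The two solutions coincide. Hence $U^\nu$ is invariant under every time translation that preserves $(f,g)$. The same argument shows that $U^\nu(t)$ depends only on the data up to time $t$.

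\textit{Step 3. Initial value problem.} Proposition \ref{global} gives global existence and \eqref{bound}. Lemma \ref{diff} with $t_0=0$ and $r=0$ gives \eqref{decay}.
\end{proof}

\section{Inviscid Limit}

\begin{proof}[\bf Proof of Theorem \ref{th2}]
\textit{Step 1. Compactness.} Let $(v^\nu,p^\nu)$ be solutions of \eqref{v}, on $\R$ or on $[0,\infty)$, with $\cN_{12}^{1/2}$ uniformly small and with $h\to h_0$ as $\nu\to0$. By \eqref{sup}, $Z^\alpha(v^\nu,p^\nu)$ is bounded in $L^\infty$ for $|\alpha|\le8$. By \eqref{gl2}, $\nabla v^\nu$ is bounded away from $\gamma_+$.

By the Arzel\`a--Ascoli theorem, a subsequence of $v^\nu$ converges in $L^2(\Omega)$, locally uniformly in time. The limit $v^0$ is Lipschitz and divergence free. It vanishes on $\gamma_-$ and is tangent to $\gamma_+$. Thus $u_s+g+v^0$ solves \eqref{Euler}, and $Z^\alpha(v^0,p^0)\in L^\infty$ for $|\alpha|\le8$.

In the collar $u\cdot N\ge c_0$. So the equations express $\p_N(v^0,p^0)$ as a smooth function of $v^0$, $Z_iv^0$ and $Z_ip^0$, as in Lemma \ref{normal} with $\nu=0$. Induction on the number of normal derivatives gives $(v^0,p^0)\in W^{8,\infty}$ in space and time. Applied to $U^\nu$, this produces a solution $U^0$ with $\norm{U^0-u_s}_{W^{8,\infty}(\R\times\Omega)}\ls\eps$.

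\textit{Step 2. The corrector.} Now let $U^0$ be any solution of \eqref{Euler} with $\norm{U^0-u_s}_{W^{8,\infty}(\R\times\Omega)}\le\eps_1$. Let $\chi_+$ be supported in $\{d<\delta_0\}$. There $\nabla d=-N$, $Z_id=0$, $\beta\cdot N=0$, and $a\ge3c_0/2$. Define
\[
B=\curl\Big(\chi_+\frac\nu a\big(e^{-ad/\nu}-1\big)\,\beta\times N\Big).
\]
Then $\dive B=0$, and $B=0$ on $\gamma_-$. On $\gamma_+$ we have $B=N\times(\beta\times N)=\beta$. So $u^{a}=U^0+B$ equals $u_s+g$ on all of $\p\Omega$. Expanding the curl,
\[
B=B^\flat+\nu B',\qquad B^\flat=\chi_+\beta e^{-ad/\nu},\qquad
B'=k_0+\Big(k_1+k_2\frac d\nu\Big)e^{-ad/\nu}.
\]
The coefficients $k_0,k_1,k_2$ do not depend on $\nu$ and are $O(\eps_1)$ in $W^{7,\infty}$. Hence, for $j+|\alpha|\le7$,
\[
|\nabla^jZ^\alpha B^\flat|\ls\eps_1\nu^{-j}e^{-c_0d/\nu},\qquad
|\nabla^jZ^\alpha B'|\ls\eps_1\big(1+\nu^{-j}e^{-c_0d/\nu}\big).
\]
A direct integration gives
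\begin{equation}\label{layer}
\norm{\mu e^{-c_0d/\nu}}\ls\nu .
\end{equation}
It follows that $[u^a-u_s]_7\ls\eps_1$.

The field $u^a$ solves the Navier--Stokes system, with the pressure of $U^0$ and the force $f+r$, where
\[
r=\p_tB+u^a\cdot\nabla B+B\cdot\nabla U^0-\nu\Delta B-\nu\Delta U^0 .
\]
Every term of $r$ is $O(\nu+e^{-c_0d/\nu})$, except possibly $(u^a\cdot N)\p_NB^\flat-\nu\p_N^2B^\flat$. For this one we use
\[
(a\p_N-\nu\p_N^2)e^{-ad/\nu}=0,\qquad u^a\cdot N-a=(U^0\cdot N-a)+\nu B'\cdot N=O(d+\nu).
\]
So it obeys the same bound. These bounds persist after applying $Z^\alpha$ with $|\alpha|\le4$, because $Z_id=0$ on the support of $B$. By \eqref{layer},
\[
\sum_{|\alpha|\le4}\norm{\mu r_\alpha}\ls\nu .
\]

Apply Lemma \ref{diff} to $U^\nu$ and $u^a$. The quantity $\cN_4(U^\nu-u^a)$ is bounded in time, so we may let $t_0\to-\infty$. We get $\norm{U^\nu-u^a}_{L^\infty(\R\times\Omega)}\ls\nu$, which is \eqref{limit}. In particular $U^0$ is the limit of $U^\nu$, and so it is unique. This proves (1).

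\textit{Step 3. Proof of (3).} Let $z$ be the difference of two Lipschitz solutions of \eqref{Euler}. Then $z=0$ on $\gamma_-$, while $z\cdot n=0$ and $u\cdot n>0$ on $\gamma_+$. The energy identity gives $\frac{d}{dt}\norm{z}^2\le C\norm{z}^2$, so the initial value determines the solution.

By Step 1, the whole family $u^\nu$ therefore converges to $u^0$ in $L^2$, uniformly on each $[0,T]$. Letting $\nu\to0$ in \eqref{decay} gives $\norm{u^0(t)-U^0(t)}_{L^\infty}\ls e^{-\sigma t}$. With \eqref{decay} and \eqref{limit},
\[
\sup_{t\ge T}\norm{u^\nu(t)-u^0(t)}\ls e^{-\sigma T}+\sqrt\nu .
\]
Since $T$ is arbitrary, (3) follows.

\textit{Step 4. Proof of (2).} Let $v_j=\p_t^jv(0)$, $0\le j\le12$, be the inviscid time derivatives. Each time derivative costs one space derivative, so $\norm{v_j}_{H^{16}}\ls\eps_0$. Take $\chi_0\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and put
\[
\tilde g=g+\chi_0(t)\sum_{j\le12}\frac{t^j}{j!}v_j .
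\]
Then $\norm{\tilde g}_{W^{13,\infty}}\ls\eps_0$. By Euler compatibility, replacing $g$ by $\tilde g$ does not change the problem \eqref{Euler}. After this replacement, the inviscid time derivatives of $v$ at $t=0$ vanish up to order $12$. This means that the new forcing $\tilde h_0$ satisfies $\PP\p_t^j\tilde h_0(0)=0$ for $j\le11$.

Now solve \eqref{v} with viscosity $\nu$, with $(\tilde g,\tilde h_0)$ in place of $(g,h)$, and with $v(0)=0$. Its time derivatives at $t=0$ also vanish up to order $12$. So the data are compatible and $\cN_{12}(0)^{1/2}\ls\eps_0$. Proposition \ref{global} gives global solutions $u^\nu$. By Step 1, they converge to a solution $u^0\in W^{8,\infty}(\R_+\times\Omega)$ of \eqref{Euler} with $u^0(0)=u_0$. It is unique by Step 3.

For $t\ge1$, the fields $u^\nu$ and $U^\nu$ have the same boundary values, and their forces differ by $\nu\Delta(u_s+g)$. Lemma \ref{diff} gives $\norm{u^\nu(t)-U^\nu(t)}_{L^\infty}\ls e^{-\sigma t}+\nu$. Letting $\nu\to0$ completes the proof.
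\end{proof}

\section{Shear Flows and Radial Flows}

In both cases \eqref{F} holds with $\theta$ the travel time from the inlet. Let $z,q\in H^1$ solve \eqref{EV} with $\re\lambda\ge0$. We must show that $z=0$.

\subsection{Shear Flows}

\begin{proof}[\bf Proof of Theorem \ref{th3}(2)]
Write $y=(x_2,x_3)$, $z=(z_1,z_\perp)$, $\Gamma=\norm{\nabla U}_{L^\infty}$, $U_-=\min U$ and $U_+=\max U$. The mean of $z_1$ over $y$ is zero for each $x_1$, by the divergence and boundary conditions.

Let $w(x_1)\ge0$ be smooth. Multiply \eqref{EV} by $w\bar z$ and use $2|z_1||z_\perp|\le|z|^2$. This gives
\begin{equation}\label{en}
-\frac12\int w'U|z|^2+\frac{w(L)}2\int_{\gamma_+}U|z|^2\le\frac\Gamma2\int w|z|^2+\Big|\int w'q\bar z_1\Big| .
\end{equation}
Next let $\phi\in H^2$ satisfy $\p_1\phi=0$ on $\gamma_\pm$. We have $\int z\cdot\nabla\bar\phi=0$ and $\int z\cdot\nabla(U\p_1\bar\phi)=0$. So multiplying \eqref{EV} by $\nabla\bar\phi$ gives
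\begin{equation}\label{pr}
\int q\,\Delta\bar\phi=2\int(z\cdot\nabla U)\p_1\bar\phi+\int_{\gamma_+}Uz_\perp\cdot\nabla_y\bar\phi .
\end{equation}
Below, hats denote Fourier coefficients in $y$, and $k\ge k_1:=2\pi/\ell$ is the modulus of a nonzero frequency.

$\bullet$ \textit{Short channels.} Suppose that $\vartheta:=L\Gamma U_+/U_-^2\le1/4$. Taking $w=1$ in \eqref{en} gives
\[
\int_{\gamma_+}U|z|^2\le\Gamma\norm{z}^2 .
\]
Let $\Delta\phi=z_1$ with the Neumann condition. Expansion in cosines of $x_1$ gives $\norm{\p_1\phi}\le(L/\pi)\norm{z_1}$. Multiplying $\p_1^2\hat\phi-k^2\hat\phi=\hat z_1$ by $\cosh kx_1$ and integrating by parts gives
\[
k^2\sinh(kL)\,\hat\phi(L)=\int_0^L\sinh(kx_1)\,\p_1\hat z_1\,dx_1 .
\]
Now $|\p_1\hat z_1|\le k|\hat z_\perp|$ and $\sinh(kx_1)/\sinh(kL)\le x_1/L$. Hence $\norm{\nabla_y\phi}_{L^2(\gamma_+)}\le\sqrt{L/3}\,\norm{z}$. By \eqref{pr},
\[
\Big|\int q\bar z_1\Big|\le\Big(\frac{\Gamma L}\pi+\sqrt{\frac{\Gamma LU_+}3}\Big)\norm{z}^2 .
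\]
Take $w=L-x_1$ in \eqref{en} and divide by $U_-$:
\[
\frac12\norm{z}^2\le\Big(\frac\vartheta2+\frac\vartheta\pi+\sqrt{\frac\vartheta3}\Big)\norm{z}^2\le0.494\,\norm{z}^2 .
\]
So $z=0$.

$\bullet$ \textit{Long channels.} Suppose that $\ell\,\Gamma U_+\le c_*U_-^2$, where $c_*\le1$. If $k_1L\le1$, then $\vartheta\le1/(2\pi)$ and the previous case applies. So assume $k_1L\ge1$. In this paragraph all constants are absolute.

The Neumann Green function of $k^2-\p_1^2$ on $(0,L)$ is
\[
\mathcal G(x_1,s)=\frac{\cosh(k\min\{x_1,s\})\cosh(k(L-\max\{x_1,s\}))}{k\sinh kL}.
\]
It satisfies $k|\mathcal G|+|\p_1\mathcal G|\le Ce^{-k|x_1-s|}$. Take $w=e^{-2Ax_1}$ with $0<A\le k_1/2$, and let $\Delta\phi=wz_1$ with the Neumann condition. Then
\[
e^{Ax_1}\big(k|\hat\phi|+|\p_1\hat\phi|\big)(x_1)\le C\int_0^Le^{-k|x_1-s|/2}e^{-As}|\hat z_1(s)|\,ds .
\]
Consequently,
\[
\norm{w^{-1/2}\p_1\phi}\le Ck_1^{-1}\norm{z}_w,\qquad
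w(L)^{-1/2}\norm{\nabla_y\phi}_{L^2(\gamma_+)}\le Ck_1^{-1/2}\norm{z}_w .
\]
Put $I_+=w(L)\int_{\gamma_+}U|z|^2$. From \eqref{en} and \eqref{pr},
\[
AU_-\norm{z}_w^2+\frac12I_+\le C\Gamma\norm{z}_w^2+CA\Big(\frac{U_+I_+}{k_1}\Big)^{1/2}\norm{z}_w .
\]
If $z\ne0$, Young's inequality gives $AU_-\le C_1(\Gamma+A^2U_+/k_1)$ for some $C_1\ge1$. The choice $A=k_1U_-/(2C_1U_+)$ then yields $\Gamma\ge k_1U_-^2/(4C_1^2U_+)$. This is impossible if $c_*<\pi/(2C_1^2)$.
\end{proof}

\subsection{Radial Flows}

\begin{proof}[\bf Proof of Theorem \ref{th3}(3)]
Write $u_s=V(r)e_r$ with $V=\pm r^{-2}$. Since $\curl u_s=0$, the equation in \eqref{EV} is
\[
\lambda z+\nabla\Pi+V\curl z\times e_r=0,\qquad\Pi=q+u_s\cdot z\in H^1 .
\]
We expand in vector spherical harmonics, which decouple. The component of degree $0$ vanishes, because $\dive z=0$ and $z\cdot n=0$. Let $Y$ be a spherical harmonic of degree $l\ge1$, let $\Lambda=l(l+1)$, and let $\nabla_S$ be the gradient on the unit sphere. The corresponding component is
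\[
z=\xi_1(r)Ye_r+\frac{\xi_2(r)}r\nabla_SY+\frac{\xi_3(r)}r\,e_r\times\nabla_SY,\qquad\Pi=\varpi(r)Y .
\]
The equations become
\[
\lambda\xi_1+\varpi'=0,\qquad
\lambda\xi_2+\varpi+V(\xi_2'-\xi_1)=0,\qquad
\lambda\xi_3+V\xi_3'=0,\qquad
(r^2\xi_1)'=\Lambda\xi_2 .
\]
All the $\xi_i$ vanish at the inlet, and $\xi_1$ vanishes at the outlet. In particular $\xi_3=0$.

Let $\tau\in[0,T]$ be the travel time from the inlet, so that $d\tau=dr/V$. The function $\zeta=V(\xi_2'-\xi_1)=-\lambda\xi_2-\varpi$ satisfies $V\zeta'=-\lambda\zeta$. Hence $\zeta=\zeta_0e^{-\lambda\tau}$, and $\psi=r^2\xi_1$ solves
\begin{equation}\label{psi}
\psi''-\frac{\Lambda}{r^2}\psi=\frac{\Lambda\zeta_0}{V}e^{-\lambda\tau},
\end{equation}
with $\psi=\psi'=0$ at the inlet and $\psi=0$ at the outlet.

Let $\kappa$ solve $\kappa''=\Lambda\kappa/r^2$, vanish at the outlet, and be positive next to it. Being convex in $r$ where it is positive, $\kappa$ increases strictly away from the outlet. Thus $d\kappa/d\tau<0$. Multiplying \eqref{psi} by $\kappa$ and integrating gives
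\[
\zeta_0\int_0^T\kappa\,e^{-\lambda\tau}d\tau=0 .
\]
For $\lambda=0$ the integral is positive. For $\lambda\ne0$ with $\re\lambda\ge0$,
\[
\re\Big(\lambda\int_0^T\kappa\,e^{-\lambda\tau}d\tau\Big)=\int_0^T\Big(-\frac{d\kappa}{d\tau}\Big)\big(1-\re e^{-\lambda\tau}\big)d\tau>0 .
\]
In either case $\zeta_0=0$. Then \eqref{psi} and the inlet conditions give $\psi=0$, so $\xi_1=\xi_2=0$. Therefore $z=0$.
\end{proof}

\end{document}
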